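\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theor]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{On ideals in the group algebras of $\SL(n,\Z)$ and $\SL(\infty,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $n\ge3$ and over an arbitrary field, every nonzero two-sided ideal in the group algebra of $\operatorname{PSL}(n,\Z)$ has finite codimension. This is a ring-theoretic form of the normal subgroup theorem. It implies that the integral group ring of $\SL(n,\Z)$ satisfies the ascending chain condition on two-sided ideals. In characteristic zero it yields a list of all ideals and of all primitive ideals. For $\SL(\infty,\Z)$, the nonzero ideals correspond to coherent local systems of finite type, and the ideals of locally finite codimension in $\operatorname{U}(\mathfrak{sl}(\infty))$ form a sublattice. The proof combines a leading term argument with measure rigidity for the diagonal group.
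\end{abstract}

\maketitle

\section{Introduction and outline of results}

This paper determines the two-sided ideals in the group algebra of $\SL(n,\Z)$, $n\ge3$, and describes those of the inductive limit $\SL(\infty,\Z)$.

When the simple modules of an algebra are beyond classification, one follows Dixmier and tries to classify their annihilators. For the enveloping algebras of $\mathfrak{sl}(\infty)$, $\mathfrak o(\infty)$, $\mathfrak{sp}(\infty)$ this programme is surveyed by I.~Penkov and A.~Petukhov in~\cite{PP1}. The primitive ideals of these algebras were classified later in~\cite{PP2, F}. The picture which emerges is that ideals are scarce and are governed by A.~Zhilinskii's coherent local systems. These are the Lie algebra version of the inductive systems used by A.~Zalesskii for locally finite groups~\cite{Z}.

The paper~\cite{PP1} proposes four tests of this picture. Are all ideals integrable? Are there only countably many of them? Do they satisfy the ascending chain condition? Is $I=I^2$ for every ideal $I$? For $\operatorname{U}(\mathfrak{sl}(n,\mathbb C))$ only the third answer is positive. We show that for the complex group algebra of $\SL(n,\Z)$ all four answers are positive already in finite rank $n\ge3$. The reason is our main result, Theorem~\ref{Tmain}:

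\smallskip
\begin{center}
\emph{for $n\ge3$ and any field $\F$, every nonzero ideal of $\F[\operatorname{PSL}(n,\Z)]$\\ has finite codimension.}
\end{center}
\smallskip

For the ideal generated by the elements $\delta-1$, where $\delta$ runs over a normal subgroup, this is the normal subgroup theorem for $\SL(n,\Z)$, see~\cite{Me, BMS}. Margulis extended that theorem to all irreducible lattices of higher rank~\cite{Ma}. Its known strengthenings, such as the classification of characters by B.~Bekka~\cite{Be} and the work of R.~Boutonnet and C.~Houdayer~\cite{BH}, concern unitary representations. They do not apply to general ideals, even over $\mathbb C$. For instance, the annihilator of the natural module $\mathbb C^n$ annihilates no nonzero unitary representation.

On the algebraic side, the closest results known to us are G.~Bergman's theorem on invariant ideals of Laurent polynomial rings~\cite{Bg} and Zalesskii's intersection theorems for solvable groups~\cite[Chapter~9]{Pa}. There are also faithfulness theorems for particular modules, such as that of K.~Ardakov and S.~Wadsley~\cite{AW}. We are not aware of an earlier description of all ideals in the group algebra of a lattice of higher rank.

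Here is how the paper is organized. The results for finite $n$ are stated in Section~\ref{S2}. In Section~\ref{S3} we show by commutative algebra that an ideal has finite codimension as soon as it contains a nonzero element supported on the hypersurface $\gamma_{n1}=0$. The difficulty is to produce such an element, since the support of a given relation is in general position.

We do this by counting. Call a matrix $\gamma$ \emph{standard} if, modulo the ideal, it is not a linear combination of smaller matrices, as in the theory of Gr\"obner bases. In Section~\ref{S5} we attach to $\gamma$ a piece of an orbit of the diagonal group on $\SL(n,\R)/\SL(n,\Z)$. If this piece enters a certain open set, then the given relation can be inserted into $\gamma$, and $\gamma$ is not standard. In Section~\ref{S4} we show that few orbits avoid an open set. Here we use the theorem of M.~Einsiedler, A.~Katok and E.~Lindenstrauss~\cite{EKL} and an estimate of S.~Kadyrov, D.~Kleinbock, E.~Lindenstrauss and G.~Margulis~\cite{KKLM}. It turns out that there are fewer standard matrices than matrices on the hypersurface. The proofs are completed in Section~\ref{S6}. Section~\ref{S7} treats $\SL(\infty,\Z)$ and makes the connection with $\operatorname{U}(\mathfrak{sl}(\infty))$.

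We list some consequences, for $n\ge3$:

$\bullet$ every infinite-dimensional simple $\F[\operatorname{PSL}(n,\Z)]$-module is faithful;

$\bullet$ every two-sided ideal of $\Z[\SL(n,\Z)]$ is finitely generated;

$\bullet$ the nonzero primitive ideals of $\mathbb C[\operatorname{PSL}(n,\Z)]$ are exactly the annihilators of the simple finite-dimensional modules.

Our method leaves the following questions unanswered.

a) Does the main result hold for every irreducible lattice in a centre-free connected semisimple Lie group of higher rank, in particular for cocompact lattices?

b) Is there a proof for $\SL(3,\Z)$ which does not use ergodic theory?

\section{Group algebras of $\SL(n,\Z)$}\label{S2}

\subsection{Conventions}
We fix a field $\F$ and an integer $n\ge3$, and put $\Gamma:=\SL(n,\Z)$. All ideals are two-sided. The standard basis of $\Z^n$ is $e_1,\dots,e_n$, and $u_{ij}:=1+e_ie_j^T$, $i\ne j$, are the elementary matrices.

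If $n$ is odd, we set $R:=\F[\Gamma]$. If $n$ is even, we denote by $z\in\Gamma$ the scalar matrix $-1$, fix a sign $\varepsilon=\pm1$, and set $R:=\F[\Gamma]/(z-\varepsilon)$. For $\varepsilon=1$ this is $\F[\operatorname{PSL}(n,\Z)]$. If $\operatorname{char}\F\ne2$, then $\F[\Gamma]$ is the direct product of the two algebras $R$.

Representatives of $\Gamma$ modulo its centre form a basis of $R$. The \emph{support} $\supp f$ of $f\in R$ is the set of basis elements occurring in $f$. Its elements are well defined up to the centre.

\subsection{Main results}\label{SSmain}

\begin{theorem}\label{Tmain}
Every nonzero ideal of $R$ has finite codimension.
\end{theorem}

\begin{theorem}\label{Tacc}
a) Let $\Gamma'\subset\Gamma$ be a subgroup of finite index which does not contain the matrix $-1$. Then every nonzero ideal of $\F[\Gamma']$ has finite codimension.

b) The rings $\F[\Gamma]$ and $\Z[\Gamma]$ satisfy the ascending chain condition on ideals.
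\end{theorem}

Suppose that $\F$ is algebraically closed of characteristic $0$. We recall the following consequence of the congruence subgroup property, see~\cite[\S16]{BMS} and~\cite{St}. Every finite-dimensional $\F[\Gamma]$-module is semisimple. The simple ones are the tensor products $V\otimes W$, where $V$ is a simple rational $\SL(n,\F)$-module and $W$ is a simple module over some group $\SL(n,\Z/m\Z)$. Let $\operatorname{Irr}R$ be the set of isomorphism classes of those $V\otimes W$ which are $R$-modules.

\begin{theorem}\label{Tzero}
Let $\F$ be algebraically closed of characteristic $0$.

a) The map $Q\mapsto\bigcap_{L\in Q}\operatorname{Ann}_RL$ is a bijection from the finite subsets of $\operatorname{Irr}R$ onto the nonzero ideals of $R$. In particular, $R$ has countably many ideals.

b) Every ideal $I$ of $R$ is the annihilator of a direct sum of simple finite-dimensional modules, and $I=I^2$.

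c) The primitive ideals of $R$ are $0$ and the ideals $\operatorname{Ann}_RL$ for $L\in\operatorname{Irr}R$. Every prime ideal is primitive.
\end{theorem}

These theorems are proved in Section~\ref{S6}.

\subsection{Elementary matrices}

\begin{lemma}\label{Lelem}
a) If an ideal $I\subset R$ contains a nonzero polynomial in $u_{1n}$, then $I$ has finite codimension. A quotient ring of $\Z[\Gamma]$ in which $(u_{1n}^a-1)^b=0$ for some $a,b\ge1$ is a finitely generated $\Z$-module.

b) The eigenvalues of $u_{1n}$ in a finite-dimensional $\F[\Gamma]$-module are roots of unity.
\end{lemma}

\begin{proof}
a) All $u_{ij}$ are conjugate in $\Gamma$. By the theorem of Carter and Keller~\cite{CK}, there is a number $\nu$ such that each element of $\Gamma$ is a product of at most $\nu$ powers of elementary matrices. Hence, in both cases, finitely many such products span the quotient.

b) The matrix $u_{1n}$ is the commutator of $u_{12}$ and $u_{2n}$, and it commutes with both. Therefore it has determinant $1$ on each of its generalized eigenspaces over the algebraic closure of $\F$.
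\end{proof}

\section{Relations supported on a hypersurface}\label{S3}

Set $Y:=\{\gamma\in\Gamma\mid\gamma_{n1}=0\}$.

\begin{proposition}\label{PY}
If an ideal $I\subset R$ contains a nonzero element supported in $Y$, then $I$ has finite codimension.
\end{proposition}

We shorten a relation by the device used in the intersection theorems of~\cite[Chapter~9]{Pa}. Let $T\subset\Gamma\times\Gamma$ be a finitely generated free abelian group consisting of pairs of unipotent matrices. It acts on $\Gamma$ and on $R$ by $(x,y)\gamma:=x\gamma y^{-1}$, and it preserves every ideal. Denote by $T_\gamma$ the stabilizer of $\gamma\in\Gamma$. No orbit contains both $\gamma$ and $-\gamma$. Hence $R$ is a direct sum of spans of orbits, and the span of $T\gamma$ is isomorphic to $\F[T/T_\gamma]$ as an $\F[T]$-module.

\begin{lemma}\label{Lsep}
Let $0\ne f\in I$, and assume that $T/T_\gamma$ is torsion free for all $\gamma\in\supp f$. Then $I$ contains a nonzero element whose support lies in $T\cdot\supp f$ and consists of matrices with one and the same stabilizer.
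\end{lemma}

\begin{proof}
Choose $\gamma_0\in\supp f$ whose stabilizer is minimal under inclusion. For each $\gamma\in\supp f$ with $T_\gamma\ne T_{\gamma_0}$, pick $t_\gamma\in T_\gamma\setminus T_{\gamma_0}$. The operator $\prod(t_\gamma-1)$ kills the span of $T\gamma$ for all these $\gamma$. It is injective on the spans of the orbits with stabilizer $T_{\gamma_0}$, because $\F[T/T_{\gamma_0}]$ is a domain. Applying it to $f$ gives the required element.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PY}]
Consider the free abelian subgroups
$$
U:=\{1+e_1\phi\mid\phi\in(\Z^n)^*,\ \phi(e_1)=0\},\qquad
U':=\{1+we_n^T\mid w\in\Z^n,\ w_n=0\}
$$
of $\Gamma$, and the subgroup $P:=\{\gamma\in\Gamma\mid\gamma e_1=\pm e_1\}$. We apply Lemma~\ref{Lsep} three times.

Step 1. Take $T=U'\times U$, which preserves $Y$. The pair $(1+we_n^T,\,1+e_1\phi)$ fixes $\gamma\in Y$ if and only if $w\,(e_n^T\gamma)=(\gamma e_1)\,\phi$. Thus $T_\gamma$ is generated by the pair with $w=\gamma e_1$ and $\phi=e_n^T\gamma$; this pair lies in $T$ because $\gamma_{n1}=0$. It is a primitive element of $T$, so $T/T_\gamma$ is torsion free. Moreover, $T_\gamma$ determines $\gamma e_1$ up to sign. We obtain a nonzero element of $I$ supported in one left coset of $P$, and hence one supported in $P$.

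Step 2. Take $T=U\times U$. For $\gamma\in P$ we have $T_\gamma=\{(\gamma y\gamma^{-1},y)\mid y\in U\}$ and $T/T_\gamma\cong U$. Two elements of $P$ have the same stabilizer if and only if they lie in one coset of the centralizer of $U$ in $P$. This centralizer is the product of $U$ and the centre of $\Gamma$. So $I$ contains a nonzero element supported in $U$.

Step 3. Take $T=\{(x,xu_{1n}^k)\mid x\in U',\ k\in\Z\}\subset U'\times U'$. For $x=1+we_n^T$ and $\gamma=1+e_1\phi\in U$ we have
$$
(x,xu_{1n}^k)\gamma=\gamma\,u_{1n}^{-k-\phi(w)}.
$$
Hence $T$ preserves $U$, and $T/T_\gamma\cong\Z$. The stabilizer $T_\gamma$ determines $\phi(e_2),\dots,\phi(e_{n-1})$, that is, the coset $\gamma\langle u_{1n}\rangle$. Therefore $I$ contains a nonzero polynomial in $u_{1n}$, and Lemma~\ref{Lelem}~a) applies.
\end{proof}

\section{Diagonal orbits which avoid an open set}\label{S4}

\subsection{Notation}
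Put $G:=\SL(n,\R)$, $X:=G/\Gamma$, and $\mathfrak a:=\{a\in\R^n\mid\sum a_i=0\}$. For $a\in\mathfrak a$, let $e^a$ be the diagonal matrix with entries $e^{a_i}$, and let $A$ be the group of these matrices. For $1\le k\le n-1$ we set
$$
\alpha_k(a):=a_k-a_{k+1},\qquad \omega_k(a):=a_1+\dots+a_k .
$$
We call $a$ \emph{dominant} if all $\alpha_k(a)$ are nonnegative. For a positive integer $M$, put
$$
B_M:=\{b\in\mathfrak a\mid M\le\alpha_k(b)\le2M\text{ for all }k\}.
$$
Further, let
$$
\varpi:=\tfrac1n(1,\dots,1,1-n),\qquad g:=e^{\varpi\log2},\qquad
u(w):=\begin{pmatrix}1_{n-1}&w\\0&1\end{pmatrix}\quad(w\in\R^{n-1}).
$$
Then $gu(w)g^{-1}=u(2w)$. For $b\in B_M$ we have $e^bu(w)e^{-b}=u(b\cdot w)$, where $w\mapsto b\cdot w$ multiplies each coordinate by a number in $[1,e^{2nM}]$.

We use the maximum norm on $\R^{n-1}$, and all cubes have sides parallel to the axes. By $\cov_N(W)$ we denote the least number of cubes of side $2^{-N}$ which cover $W\subset\R^{n-1}$. The signs $\ll$, $\gg$ denote inequalities up to a positive constant factor.

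The goal of this section is the following estimate.

\begin{proposition}\label{Pdyn}
Let $\Omega\subset X$ be open and nonempty, and let $M$ be sufficiently large. Then, for any $x\in X$ and any bounded set $W\subset\R^{n-1}$, the sets
$$
W_N:=\{w\in W\mid e^bg^ju(w)x\notin\Omega\text{ for all }b\in B_M\text{ and }0\le j<N\}
$$
satisfy $\cov_N(W_N)\ll2^{(n-1-3/8)N}$, with a constant independent of $N$.
\end{proposition}

What will matter about the number $3/8$ is that it exceeds $1/n$.

\subsection{Two results from homogeneous dynamics}
We write $h_\mu(g)$ for the entropy of $g$ with respect to an invariant probability measure $\mu$. The general facts on entropy which we use can be found in~\cite{W}.

\begin{theorem}[{\cite[Theorem 1.3]{EKL}}]\label{TEKL}
Let $\mu$ be an $A$-invariant ergodic probability measure on $X$, where $n\ge3$. If some element of $A$ has positive entropy, then $\mu$ is the invariant probability measure on a closed orbit of a closed connected subgroup $L\supset A$.
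\end{theorem}

\begin{lemma}\label{Lent}
Let $\mu$ be an $A$-invariant probability measure on $X$ which vanishes on a nonempty open set. Then $h_\mu(g)\le(n-2)\log2$.
\end{lemma}

\begin{proof}
By ergodic decomposition we may assume that $\mu$ is ergodic and has positive entropy. Let $L$ be as in Theorem~\ref{TEKL}. Then $L\ne G$, since $\mu$ does not have full support. The Lie algebra $\mathfrak l$ of $L$ is spanned by diagonal matrices and matrix units. The entropy of $g$ equals the logarithm of the expanding Jacobian of $\operatorname{Ad}g$ on $\mathfrak l$. This is $r\log2$, where $r$ is the number of $i<n$ with $e_ie_n^T\in\mathfrak l$.

The group $L$ contains a lattice, so it is unimodular. Hence $\det(\operatorname{Ad}g|_{\mathfrak l})=1$, and $r$ is also the number of $i<n$ with $e_ne_i^T\in\mathfrak l$. If $r=n-1$, these matrix units generate $\mathfrak{sl}(n,\R)$. Therefore $r\le n-2$.
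\end{proof}

The second result controls excursions to infinity. Put $g_t:=e^{nt\varpi}$.

\begin{theorem}[{\cite[Theorem 1.5]{KKLM}, for blocks of sizes $n-1$ and $1$}]\label{TKKLM}
There is a function $C$ on $X$, and for every sufficiently large $t$ a compact set $Q(t)\subset X$, with the following property. Let $x\in X$, $0<\delta<1$ and $\ell\ge1$. Consider the set of $w$ in the unit ball for which at least $\delta\ell$ of the points $g_{it}u(w)x$, $1\le i\le\ell$, lie outside $Q(t)$. This set can be covered by $C(x)\,t^{3\ell}e^{(n-\delta)(n-1)t\ell}$ balls of radius $e^{-nt\ell}$.
\end{theorem}

\begin{lemma}\label{Lcusp}
There is a compact set $Q\subset X$ with the following property. For $x\in X$ and a bounded set $W\subset\R^{n-1}$, let $W'_N$ be the set of $w\in W$ for which at least $\frac35N$ of the points $g^ju(w)x$, $0\le j<N$, lie outside $Q$. Then $\cov_N(W'_N)\ll2^{(n-1-0.39)N}$.
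\end{lemma}

\begin{proof}
Replacing $x$ by finitely many points $u(w_0)x$, we may assume that $W$ is the unit ball. Choose $t$ so that $g_t=g^r$ for a large integer $r$, and set $Q:=\bigcup_{0\le i<r}g^iQ(t)$. For large $N$, the set $W'_N$ lies in the set of Theorem~\ref{TKKLM} with $\ell=\lfloor N/r\rfloor$ and $\delta=0.59$. Therefore
$$
\cov_N(W'_N)\ll t^{3N/r}\,2^{(n-1-0.59(n-1)/n)N}.
$$
Since $0.59(n-1)/n>0.39$, the claim follows if $r$ is large enough.
\end{proof}

\subsection{Proof of Proposition~\ref{Pdyn}}
We turn a large set of points into a measure of large entropy, as in the proof of the variational principle. This step is familiar from~\cite{EKL}, and from~\cite{ELMV} in the presence of a cusp.

We may assume that $W$ is the unit cube. Suppose that the estimate fails for a sequence $M\to\infty$, with points $x=x_M$.

Step 1: construction of a measure. Let $B'_M$ be the finite set of $b\in B_M$ for which all $\alpha_k(b)$ are integers. For each $M$ in our sequence and each constant $c$, there are arbitrarily large $N$ such that $W_N$ contains $c\,2^{(n-1-3/8)N}$ points at pairwise distances greater than $2^{-N}$.

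We have $e^bg^ju(w)x=g^ju(b\cdot w)e^bx$, and $w\mapsto b\cdot w$ does not decrease distances. Apply Lemma~\ref{Lcusp} to each point $e^bx$ with $b\in B'_M$, and discard the exceptional $w$. As $0.39>3/8$, we find $N=N_M\ge M^2$ and a set $E\subset W_N$ such that

$\bullet$ $|E|\ge2^{(n-1-3/8)N}$, and the points of $E$ are at pairwise distances greater than $2^{-N}$;

$\bullet$ for all $w\in E$ and $b\in B'_M$, at least $\frac25N$ of the points $g^je^bu(w)x$, $0\le j<N$, lie in $Q$.

Let $\nu_b$ be the image of the uniform probability measure on $E$ under the map $w\mapsto e^bu(w)x$. Set
$$
\bar\nu_b:=\frac1N\sum_{0\le j<N}g^j_*\nu_b,\qquad
\mu_M:=\frac1{|B'_M|}\sum_{b\in B'_M}\bar\nu_b .
$$
The action of $G$ extends to the one-point compactification $\bar X$ of $X$. Passing to a subsequence, we may assume that $\mu_M$ converges weakly to a probability measure $\bar\mu$ on $\bar X$. It is invariant under $g$ and under the lattice $\{e^b\mid\alpha_k(b)\in\Z\text{ for all }k\}$ in $A$. Also
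$$
q:=\bar\mu(X)\ge\bar\mu(Q)\ge\tfrac25 .
$$
Put $\mu:=q^{-1}\bar\mu|_X$.

Step 2: an upper bound for the entropy. Fix $a\in\mathfrak a$. If $a+b\in B_M$, then $\bar\nu_b(e^{-a}\Omega)=0$ by the definition of $W_N$. The proportion of such $b$ in $B'_M$ tends to $1$. Since $\Omega$ is open, it follows that $\mu(e^{-a}\Omega)=0$.

Let $\mu'$ be the average of the measures $(e^a)_*\mu$ over a fundamental domain of the above lattice. It is $A$-invariant and vanishes on $\Omega$. Moreover, $h_{\mu'}(g)=h_\mu(g)$, because entropy is affine and $e^a$ commutes with $g$. Lemma~\ref{Lent} now gives
\begin{equation}\label{Eupper}
h_{\bar\mu}(g)=q\,h_\mu(g)\le q(n-2)\log2 .
\end{equation}

Step 3: a lower bound for the entropy. Take a compact set $K\subset X$ whose boundary has $\bar\mu$-measure zero. Choose $r\in(0,1)$ so that $u(v)y\ne y$ whenever $y\in K$ and $0<|v|\le r$. By compactness, $K$ has a finite partition into sets with $\bar\mu$-null boundaries which are so small that
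\begin{equation}\label{Eatom}
y\text{ and }u(v)y\text{ lie in one set of the partition},\ |v|\le r
\quad\Longrightarrow\quad|v|<r/2 .
\end{equation}
Adding the set $\bar X\setminus K$, we obtain a partition $\xi$ of $\bar X$. Write $\xi^\ell:=\bigvee_{j=0}^{\ell-1}g^{-j}\xi$.

Fix $M$ and $b\in B'_M$, and put $y_j(v):=g^ju(v)e^bx$. Then
$$
y_j(v')=u(2^j(v'-v))\,y_j(v).
$$
Fix an atom of $\xi^N$, and let $E'$ be the set of $v\in b\cdot E$ for which $y_0(v)$ lies in this atom. For $v\in E'$, the atom of $\xi$ which contains $y_j(v)$ depends only on $j$. Let $m_j$ be the number of $i<j$ for which this atom is $\bar X\setminus K$.

We claim that, for $0\le j\le N$, the set $E'$ can be covered by $C_M2^{(n-1)m_j}$ cubes of side $r2^{-j}$, where $C_M:=(e^{2nM}/r+1)^{n-1}$. This is clear for $j=0$. If the atom at time $j$ is $\bar X\setminus K$, we cut each cube into $2^{n-1}$ smaller cubes. Otherwise, by~(\ref{Eatom}), the part of $E'$ in each cube has diameter less than $r2^{-j-1}$, so it fits into a single cube of side $r2^{-j-1}$. This proves the claim.

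A cube of side $r2^{-N}$ contains at most one point of $b\cdot E$. Thus $|E'|\le C_M2^{(n-1)m_N}$. The mean value of $m_N$ over $E$ is $N\bar\nu_b(\bar X\setminus K)$. Hence, with $H$ denoting the entropy of a partition,
$$
\log|E|\le H_{\nu_b}(\xi^N)+N\,\bar\nu_b(\bar X\setminus K)\,(n-1)\log2+\log C_M .
$$
For fixed $\ell$ and large $N$ we have the standard inequality
$$
H_{\nu_b}(\xi^N)\le\tfrac N\ell\, H_{\bar\nu_b}(\xi^\ell)+2\ell\log|\xi|,
$$
see the proof of~\cite[Theorem 8.6]{W}. We divide by $N$ and average over $b$, using the concavity of $H$ in the measure. Then we let $M\to\infty$, noting that $\log C_M=o(N)$. Finally we let $\ell\to\infty$. The result is
$$
(n-1-\tfrac38)\log2\le h_{\bar\mu}(g)+\bar\mu(\bar X\setminus K)\,(n-1)\log2 .
$$
Let $K$ exhaust $X$. By~(\ref{Eupper}),
$$
n-1-\tfrac38\le q(n-2)+(1-q)(n-1)=n-1-q .
$$
This contradicts $q\ge\frac25$.\qed

\section{Standard matrices}\label{S5}

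In this section $I$ is a fixed nonzero proper ideal of $R$.

\subsection{Heights}
Every $\gamma\in G$ can be written as $\gamma=\kappa_1e^d\kappa_2$, where $\kappa_1,\kappa_2\in\operatorname{SO}(n)$ and $d=d(\gamma)\in\mathfrak a$ is dominant. The Euclidean operator norm of the $k$-th exterior power is $\|\wedge^k\gamma\|=e^{\omega_k(d)}$.

Fix an integer $p\ge2$ so large that
\begin{equation}\label{Ep}
(n^2-n-1)\,n^{-1/p}>n^2-n-\tfrac98 .
\end{equation}
For $t\in\R$ put $t^+:=\max(t,0)$. Define the \emph{height} by
$$
\hgt(a):=\sum_i(a_i^+)^p\quad(a\in\mathfrak a),\qquad\hgt(\gamma):=\hgt(d(\gamma)).
$$
Only finitely many elements of $\Gamma$ have height below a given bound. The function $\hgt$ on $\mathfrak a$ is convex and symmetric. By Karamata's inequality,
\begin{equation}\label{Ekar}
\omega_k(d(\gamma))\le\omega_k(a)\text{ for all }k\quad\Longrightarrow\quad\hgt(\gamma)\le\hgt(a).
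\end{equation}

For dominant $d\ne0$ and $1\le k\le n-1$, set
$$
\lambda_k(d):=d_1^{1-p}\bigl((d_k^+)^{p-1}-(d_{k+1}^+)^{p-1}\bigr).
$$
As $d_n<0$, the vector $\lambda(d)$ belongs to the simplex $\Sigma:=\{\lambda\mid\lambda_k\ge0,\ \sum\lambda_k=1\}$. The mean value theorem gives
\begin{equation}\label{Elam}
\lambda_k(d)\le(p-1)\,\alpha_k(d)/d_1 .
\end{equation}
For $\delta$ in a bounded subset of $\mathfrak a$ and $d_1\ge1$, Taylor's formula gives
\begin{equation}\label{Etay}
\hgt(d+\delta)-\hgt(d)=p\,d_1^{p-1}\Bigl(\sum_k\lambda_k(d)\,\omega_k(\delta)+O(1/d_1)\Bigr).
\end{equation}

We call $\gamma\in\Gamma$ \emph{standard} if its image in $R/I$ is not a linear combination of images of elements of $\Gamma$ of strictly smaller height. By induction, every element of $\Gamma$ is congruent modulo $I$ to a linear combination of standard elements of no greater height.

\subsection{Leading terms}
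Let $\Delta_k(h)$ be the upper left $k\times k$ minor of $h\in G$. If all these minors are nonzero and $\lambda\in\Sigma$, we set
$$
\Phi_\lambda(h):=\sum_{k=1}^{n-1}\lambda_k\log|\Delta_k(h)| .
$$

\begin{lemma}\label{Llead}
For every $\lambda\in\Sigma$ there exist $\zeta\in G$ and an element $1+\sum_{s\in S}f_s\,s$ of $I$, where $S\subset\Gamma$ is finite and $f_s\in\F$, such that $\Phi_\lambda(\zeta s\zeta^{-1})$ is defined and negative for all $s\in S$.
\end{lemma}

\begin{proof}
Take $0\ne f\in I$, and put $S_0:=\supp f$. We first find $\zeta_1,\zeta_2\in G$ such that the numbers $\Phi_\lambda(\zeta_1s\zeta_2)$, $s\in S_0$, are defined and pairwise distinct.

Let $k$ be the largest index with $\lambda_k>0$. A nonscalar matrix fixes only a proper subvariety of the Grassmannian of $k$-planes. So we can choose $\zeta_2$ such that the planes
$$
F_s:=s\zeta_2\operatorname{span}\{e_1,\dots,e_k\},\qquad s\in S_0,
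$$
are pairwise distinct. Choose the first $k-1$ rows of $\zeta_1$ generically. Then $\Delta_j(\zeta_1s\zeta_2)\ne0$ for $j<k$, and the common kernel of these rows meets the planes $F_s$ in pairwise distinct lines.

As a function of the $k$-th row $\rho$ of $\zeta_1$, the minor $\Delta_k(\zeta_1s\zeta_2)$ equals $\rho(v_s)$, where $v_s$ spans the line in $F_s$. Hence
$$
\Phi_\lambda(\zeta_1s\zeta_2)=\lambda_k\log|\rho(c_sv_s)|,
$$
with $c_s>0$ independent of $\rho$. For generic $\rho$ these numbers are finite and pairwise distinct. We choose the remaining rows generically and rescale the last one to get $\det\zeta_1=1$.

Let $s_0\in S_0$ give the largest value. Write $\zeta_1s_0\zeta_2=b^-u^+$, where $b^-$ is lower triangular and $u^+$ is upper unitriangular. Put $\zeta:=u^+\zeta_2^{-1}$. Then
$$
\zeta s_0^{-1}s\zeta^{-1}=(b^-)^{-1}(\zeta_1s\zeta_2)(u^+)^{-1},
$$
and so $\Delta_j(\zeta s_0^{-1}s\zeta^{-1})=\Delta_j(\zeta_1s\zeta_2)/\Delta_j(\zeta_1s_0\zeta_2)$ for all $j$. A scalar multiple of $s_0^{-1}f$ is the required element.
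\end{proof}

\begin{proposition}\label{Pavoid}
There is a finite family $\mathcal O$ of nonempty open subsets of $X$ such that, for every sufficiently large $M$, there is a number $D$ with the following property. If $\gamma=\kappa_1e^d\kappa_2\in\Gamma$ is standard and $d_1\ge D$, then some $\Omega\in\mathcal O$ contains none of the points
$$
e^{b+t\varpi}\kappa_2\Gamma,\qquad b\in B_M,\quad0\le t\le\alpha_{n-1}(d)-(2n+3)M .
$$
\end{proposition}

\begin{proof}
The conclusion of Lemma~\ref{Llead} is an open condition on $(\lambda,\zeta)$, and $\Sigma$ is compact. We can therefore cover $\Sigma$ by finitely many sets $\Sigma'$, and attach to each of them an element $1+\sum_{s\in S}f_ss\in I$ and a nonempty relatively compact open set $V\subset G$, so that the following holds for some $\theta>0$. For $\lambda\in\Sigma'$, $\zeta\in V$, $s\in S$ and $h=\zeta s\zeta^{-1}$,
\begin{equation}\label{Etheta}
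\Phi_\lambda(h)\le-\theta,\qquad|\Delta_k(h)|\ge\theta\quad\text{for all }k .
\end{equation}
These matrices $h$ lie in a fixed compact set. Let $\mathcal O$ consist of the images of the sets $V$ in $X$.

Given $\gamma$, choose a set $\Sigma'$ containing $\lambda:=\lambda(d)$. Suppose that $e^a\kappa_2=\zeta y$ with $\zeta\in V$ and $y\in\Gamma$, for some $a=b+t\varpi$ as in the statement. We will show that $\gamma$ is not standard. Multiplying our element of $I$ by $\gamma y^{-1}$ on the left and by $y$ on the right, we get
$$
\gamma+\sum_{s\in S}f_s\gamma_s\in I,\qquad
\gamma_s:=\gamma y^{-1}sy=\kappa_1e^{d-a}\,h\,e^a\kappa_2,\qquad h=\zeta s\zeta^{-1}.
$$
It suffices to prove that $\hgt(\gamma_s)<\hgt(\gamma)$ for all $s\in S$.

For $c\in\mathfrak a$, the operator $\wedge^ke^c$ is diagonal. Its entry for a $k$-element subset $J\subset\{1,\dots,n\}$ is
$$
\exp\Bigl(\omega_k(c)-\sum_jm_j\alpha_j(c)\Bigr),\qquad m_j:=\min(j,k)-|J\cap\{1,\dots,j\}| .
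$$
Here $0\le m_j\le m_k\le n$, and $m_k\ge1$ unless $J=\{1,\dots,k\}$. In our situation
$$
\alpha_j(a)\ge M,\qquad\alpha_j(d-a)\ge-2M\qquad\text{for all }j .
$$

Call $k$ \emph{wide} if $\alpha_k(d)\ge(2n+3)M$. In this case $\alpha_k(d-a)\ge(2n+1)M$; for $k=n-1$ this follows from the bound on $t$. Thus, for wide $k$ and for both $c=a$ and $c=d-a$, the operator $e^{-\omega_k(c)}\wedge^ke^c$ differs from the projection onto $e_1\wedge\dots\wedge e_k$ by an operator of norm at most $e^{-M}$. Therefore
$$
\|\wedge^k\gamma_s\|\le e^{\omega_k(d)}\bigl(|\Delta_k(h)|+3e^{-M}\|\wedge^kh\|\bigr).
$$
By~(\ref{Etheta}), for sufficiently large $M$ this gives
\begin{equation}\label{Eeps}
\omega_k(d(\gamma_s))\le\omega_k(d)+\epsilon_k
\end{equation}
with $\epsilon_k:=\log|\Delta_k(h)|+\theta/2$.

If $k$ is not wide, the same description of the entries shows that~(\ref{Eeps}) holds with $\epsilon_k:=2n^2M+\log\|\wedge^kh\|$. For such $k$ we have $\lambda_k=O(M/d_1)$ by~(\ref{Elam}).

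Now fix $M$. All $\epsilon_k$ are bounded in absolute value, and
$$
\sum_k\lambda_k\epsilon_k\le\Phi_\lambda(h)+\theta/2+O(1/d_1)\le-\theta/2+O(1/d_1).
$$
Define $\delta\in\mathfrak a$ by $\omega_k(\delta)=\epsilon_k$. By~(\ref{Ekar}), (\ref{Eeps}) and~(\ref{Etay}), we have
$$
\hgt(\gamma_s)\le\hgt(d+\delta)<\hgt(\gamma)
$$
once $d_1$ is large enough.
\end{proof}

\subsection{The number of standard matrices}

\begin{proposition}\label{Pcount}
For $L\ge1$, the number of standard $\gamma\in\Gamma$ with $\|\gamma\|\le e^L$ is $\ll L^{n-1}e^{(n^2-n-3n/8)L}$.
\end{proposition}

\begin{proof}
Let $\mathcal O$ be as in Proposition~\ref{Pavoid}. Choose a neighbourhood $\mathcal V$ of $1$ in $G$ and, for each $\Omega\in\mathcal O$, a nonempty open set $\Omega'$ with $\mathcal V^2\Omega'\subset\Omega$.

Let $\kappa\in\operatorname{SO}(n)$. There is a signed permutation matrix $\pi\in\Gamma$ such that the line through $\pi^{-1}\kappa^{-1}e_n$ is spanned by a vector $(-w,1)^T$ with $|w|\le1$. Then $\kappa\pi u(w)^{-1}$ preserves the line $\R e_n$. Hence
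\begin{equation}\label{Edec}
\kappa\pi=u^-\,m\,u(w),
\end{equation}
where $m$ is block diagonal with blocks of sizes $n-1$ and $1$, and $u^-$ is the transpose of some $u(w')$. Both $u^-$ and $m$ lie in compact sets independent of $\kappa$.

Fix $M$ so large that Proposition~\ref{Pavoid} holds, that Proposition~\ref{Pdyn} holds for all the sets $\Omega'$, and that $e^au^-e^{-a}\in\mathcal V$ for all our $u^-$ and all $a=b+t\varpi$ with $b\in B_M$, $t\ge0$. The last condition can be met because $e^au^-e^{-a}=1+O(e^{-M})$. Then fix a finite set of block diagonal matrices $m'$ such that each of our $m$ satisfies
$$
e^bm\,m'^{-1}e^{-b}\in\mathcal V\quad\text{for all }b\in B_M
$$
for one of them. Note that $g$ commutes with $m$ and $m'$.

Fix a dominant $d^0$ with $d^0_1\le L$, and put $\alpha:=\alpha_{n-1}(d^0)$. Consider the standard elements $\gamma=\kappa_1e^d\kappa_2$ with $d_1\ge D$ and $\max_i|d_i-d_i^0|\le1$. Let $N$ be the integer part of $(\alpha-2-(2n+3)M)^+/\log2$, so that $e^\alpha\ll2^N\ll e^\alpha$.

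Apply~(\ref{Edec}) to $\kappa_2$. By Proposition~\ref{Pavoid} and our choices, there are $\Omega\in\mathcal O$ and $m'$ such that
$$
e^bg^j\,m'u(w)\Gamma\notin\Omega'\qquad\text{for all }b\in B_M,\ 0\le j<N .
$$
Now $m'u(w)=u(m'\cdot w)m'$, where $w\mapsto m'\cdot w$ is an invertible linear map. There are only finitely many triples $(\Omega,m',\pi)$. So Proposition~\ref{Pdyn}, applied with $x=m'\Gamma$, shows that the lines $\R\kappa_2^{-1}e_n$ lie in a union of $\ll e^{(n-1-3/8)\alpha}$ balls of radius $\ll e^{-\alpha}$ in projective space. By Lemma~\ref{LA1} of the Appendix, the number of our $\gamma$ is
$$
\ll\exp\Bigl(2\sum_k\omega_k(d^0)-\tfrac38\,\alpha\Bigr).
$$

Since $\alpha_{n-1}=2\omega_{n-1}-\omega_{n-2}$, the exponent is a linear combination of the numbers $\omega_k(d^0)$ with positive coefficients. As $\omega_k(d^0)\le kL$, it is at most $(n^2-n-3n/8)L$. Finally, $\ll L^{n-1}$ points $d^0$ suffice to account for all dominant $d$ with $d_1\le L$, and only finitely many $\gamma$ have $d_1<D$.
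\end{proof}

\section{Proofs of the results of Subsection~\ref{SSmain}}\label{S6}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Let $I$ be a nonzero proper ideal. Denote by $R_L$ the span in $R/I$ of the elements of $\Gamma$ of height at most $L^p$. It is spanned by standard elements of height at most $L^p$, and these satisfy $\|\gamma\|\le e^L$. Since $3n/8\ge9/8$, Proposition~\ref{Pcount} yields
$$
\dim R_L\ll L^{n-1}e^{(n^2-n-9/8)L}.
$$

On the other hand, every $\gamma$ with $\log\|\gamma\|\le n^{-1/p}L$ has height at most $L^p$. By Lemma~\ref{LA2} of the Appendix, the number of such $\gamma$ in $Y$, counted modulo the centre, is
$$
\gg\exp\bigl((n^2-n-1)\,n^{-1/p}L\bigr).
$$
By~(\ref{Ep}), this exceeds $\dim R_L$ for large $L$. Hence $I$ contains a nonzero element supported in $Y$, and Proposition~\ref{PY} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tacc}]
a) Let $\Gamma''\subset\Gamma'$ be a normal subgroup of finite index in $\Gamma$. It is Zariski dense in $\SL(n)$. For $s,t,s',t'\in\Gamma'$, the equation $sxt=s'xt'$ can hold for all $x$ only if $s'^{-1}s=t't^{-1}$ is central, which means that $s=s'$ and $t=t'$. So, given finitely many distinct pairs $(s,t)$ of elements of $\Gamma'$, the products $sxt$ are distinct for some $x\in\Gamma''$. In particular, the product of two nonzero ideals of $\F[\Gamma'']$ is nonzero.

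Let $I'$ be a nonzero ideal of $\F[\Gamma']$. Take $0\ne f\in I'$ whose support meets the least possible number of cosets of $\Gamma''$. We may assume that $f=f_1+f_2$, where $0\ne f_1\in\F[\Gamma'']$ and the support of $f_2$ is disjoint from $\Gamma''$. For $x\in\Gamma''$, the element
$$
f_1xf-fxf_1=f_1xf_2-f_2xf_1
$$
of $I'$ meets fewer cosets, so it vanishes. By the previous paragraph this forces $f_2=0$.

Thus $I'\cap\F[\Gamma'']\ne0$. The intersection $J$ of the finitely many $\Gamma$-conjugates of this ideal contains their product, so $J\ne0$. Now $\F[\Gamma'']$ embeds into $R$, and $JR$ is an ideal of $R$ with $JR\cap\F[\Gamma'']=J$. By Theorem~\ref{Tmain}, the ideal $J$ has finite codimension in $\F[\Gamma'']$. Hence $I'\supset J\,\F[\Gamma']$ has finite codimension in $\F[\Gamma']$.

b) For even $n$, the bimodule $\F[\Gamma]$ is an extension of the two algebras $R$, as one sees from the ideal $(z-1)$. The same holds over $\Z$. So it suffices to treat $R$ and its analogue $R_\Z$ with integer coefficients. For $R$ the claim follows at once from Theorem~\ref{Tmain}. The cases $\F=\F_\ell$, $\ell$ prime, then show that $R_\Z/mR_\Z$ is a noetherian bimodule for every $m\ge1$.

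Let $I\subset R_\Z$ be a nonzero ideal, and put $J:=R_\Z\cap\mathbb QI$. By Theorem~\ref{Tmain} over $\mathbb Q$ and Lemma~\ref{Lelem}, the ring $R_\Z/J$ is a finitely generated $\Z$-module. It is therefore a finitely presented ring, and $J$ is a finitely generated ideal. Consequently $mJ\subset I$ for some $m\ge1$. The bimodule $I/mJ$ lies in $J/mJ$, which embeds into $R_\Z/mR_\Z$. So $I/mJ$ is finitely generated, and hence so is $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tzero}]
If $I\ne0$, then $R/I$ is finite dimensional, and therefore semisimple. This proves a).

The finite quotients of $\Gamma$ separate the points of $\F[\Gamma]$, so $0$ is also the annihilator of a direct sum of simple finite-dimensional modules. Thus every ideal is an intersection of primitive ideals. Applying this to $I^2$ gives $I\subset I^2$, and b) follows.

By a), a nonzero prime ideal is the annihilator of some $L\in\operatorname{Irr}R$. It remains to see that $0$ is primitive. As $R$ is a free right $\F[u_{1n}^{\pm1}]$-module, the left ideal $R(u_{1n}-2)$ is proper. Hence there is a simple $R$-module in which $u_{1n}$ has the eigenvalue $2$. This module is infinite dimensional by Lemma~\ref{Lelem}~b), so its annihilator is $0$ by Theorem~\ref{Tmain}.
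\end{proof}

\section{Coherent local systems and ideals for $\SL(\infty,\Z)$}\label{S7}

In this section $\F$ is algebraically closed of characteristic $0$. We write $\Gamma(n):=\SL(n,\Z)$, and let $\Gamma(\infty)$ be the union of these groups under the upper left corner inclusions.

We adapt the terminology of~\cite[Section 4]{PP1}. A \emph{coherent local system of finite type} is a sequence $Q=\{Q_n\}_{n\ge3}$, where $Q_n$ is a finite set of isomorphism classes of simple finite-dimensional $\F[\Gamma(n)]$-modules, and $Q_n$ is exactly the set of simple constituents of the restrictions of the members of $Q_{n+1}$. We attach to $Q$ the ideal
$$
\operatorname{I}(Q):=\bigcup_n\ \bigcap_{L\in Q_n}\operatorname{Ann}_{\F[\Gamma(n)]}L .
$$
An ideal of $\F[\Gamma(\infty)]$ is \emph{integrable} if it is the annihilator of a module which is locally finite over each $\Gamma(n)$.

\begin{theorem}\label{Tinf}
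a) The map $Q\mapsto\operatorname{I}(Q)$ is an order-reversing bijection from the coherent local systems of finite type onto the nonzero ideals of $\F[\Gamma(\infty)]$. Every nonzero ideal $I$ is integrable and satisfies $I=I^2$.

b) The ideals of $\F[\Gamma(\infty)]$ which contain a power of $u_{12}-1$ form a lattice isomorphic to the lattice of ideals of locally finite codimension in $\operatorname{U}(\mathfrak{sl}(\infty))$.
\end{theorem}

\begin{proof}
a) Let $I\ne0$, and put $I_n:=I\cap\F[\Gamma(n)]$. For large odd $n$, the ideal $I_n$ has finite codimension by Theorem~\ref{Tmain}. Hence this holds for all $n$. The algebras $\F[\Gamma(n)]/I_n$, $n\ge3$, are semisimple, and each embeds into the next. Their sets of simple modules therefore form a coherent local system $Q$ of finite type with $I=\operatorname{I}(Q)$.

Conversely, for any $Q$, coherence shows that the simple modules annihilated by $\operatorname{I}(Q)\cap\F[\Gamma(n)]$ are exactly the members of $Q_n$. So the map is a bijection. The module $\F[\Gamma(\infty)]/I$ is locally finite over each $\Gamma(n)$, and its annihilator is $I$. Finally, $I_n=I_n^2$ for odd $n$ by Theorem~\ref{Tzero}.

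b) If $u_{12}$ acts unipotently on $V\otimes W$, then it acts trivially on $W$, and $W$ is trivial. Thus the ideals in question correspond to the systems $Q$ which consist of rational modules. By Zariski density, these are the coherent local systems of finite type for $\mathfrak{sl}(\infty)$. According to~\cite[Proposition 4.5~a)]{PP1}, the lattice of such systems is antiisomorphic to the lattice of ideals of locally finite codimension in $\operatorname{U}(\mathfrak{sl}(\infty))$.
\end{proof}

\begin{remark}
The finiteness of the codimension of $I_n$ already follows from Proposition~\ref{PY}, since $\Gamma(n)$ lies in the hypersurface $Y$ of $\Gamma(n+1)$. It is in finite rank, where no spare coordinate is available, that Sections~\ref{S4} and~\ref{S5} are needed.
\end{remark}

\appendix
\section{Counting integer matrices}

\begin{lemma}\label{LA1}
Let $c\ge1$, let $d^0\in\mathfrak a$ be dominant, put $\alpha:=\alpha_{n-1}(d^0)$, and let $\ell\subset\R^n$ be a line. Consider the elements $\gamma=\kappa_1e^d\kappa_2$ of $\Gamma$ such that $\max_i|d_i-d^0_i|\le1$ and the angle between $\R\kappa_2^{-1}e_n$ and $\ell$ is at most $ce^{-\alpha}$. Their number is
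$$
\ll\exp\Bigl(2\sum_k\omega_k(d^0)-(n-1)\alpha\Bigr),
$$
with a constant depending only on $n$ and $c$.
\end{lemma}

\begin{proof}
Choose a compact neighbourhood $\mathcal U$ of $1$ in $G$ such that the sets $\mathcal U\gamma$, $\gamma\in\Gamma$, are disjoint and $\|h^{\pm1}\|\le2$ for $h\in\mathcal U$. Let $\gamma$ be as in the statement, and let $\gamma'=\kappa_1'e^{d'}\kappa_2'\in\mathcal U\gamma$. Then $|d'_i-d_i|\le\log2$ for all $i$.

The unit vector $v:=\kappa_2^{-1}e_n$ satisfies $\|\gamma'v\|\le2e^{d_n}$. So its component orthogonal to $\kappa_2'^{-1}e_n$ has length at most $2e^{d_n-d'_{n-1}}\ll e^{-\alpha}$. Thus the angle between $\R\kappa_2'^{-1}e_n$ and $\ell$ is $\ll e^{-\alpha}$, which confines $\kappa_2'$ to a subset of $\operatorname{SO}(n)$ of measure $\ll e^{-(n-1)\alpha}$.

In the coordinates $(\kappa_1',d',\kappa_2')$, the Haar measure of $G$ has density $\prod_{i<j}\sinh(d'_i-d'_j)$. This is $\ll\exp(2\sum_k\omega_k(d^0))$. Comparing volumes, we obtain the claim.
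\end{proof}

\begin{lemma}\label{LA2}
For large $T$, the number of $\gamma\in Y$ with $\|\gamma\|\le T$ is $\gg T^{n^2-n-1}$.
\end{lemma}

\begin{proof}
We use the sieve of Ekedahl and Poonen~\cite[Theorem 3.1]{Po}. It states that, if $f_1,f_2\in\Z[x_1,\dots,x_r]$ are coprime over $\mathbb Q$, then the positive integer points with $\gcd(f_1,f_2)=1$ have density $\prod_\ell(1-c_\ell\,\ell^{-r})$. Here $\ell$ runs over the primes, and $c_\ell$ is the number of common zeros of $f_1,f_2$ modulo $\ell$.

Consider $n\times(n-1)$ matrices $(x_{ij})$ with $x_{n1}=0$, so that $r=n^2-n-1$. Let $f_1$ and $f_2$ be the maximal minors which omit the last and the first row respectively. The polynomial $f_1$ is irreducible and involves $x_{11}$, while $f_2$ is nonzero and does not involve $x_{11}$. So they are coprime, and $c_\ell=O(\ell^{r-2})$. Also $c_\ell<\ell^r$, since $f_1$ takes the value $1$. Hence the density is positive, and there are $\gg T^r$ such matrices with entries at most $T$ and with coprime maximal minors.

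Each of them can be completed by a last column to an element of $Y$. The component of this column orthogonal to the other columns has length at most $1$. After subtracting an integral combination of the other columns, we get an element of $Y$ of norm $\ll T$. It remains to rescale $T$.
\end{proof}

\begin{thebibliography}{KKLM}

\bibitem[AW]{AW} K. Ardakov, S. Wadsley, \emph{Verma modules for Iwasawa algebras are faithful}, M\"unster J. Math. 7 (2014), 5--26.

\bibitem[BMS]{BMS} H. Bass, J. Milnor, J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\operatorname{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem[Be]{Be} B. Bekka, \emph{Operator-algebraic superrigidity for $\SL_n(\Z)$, $n\ge3$}, Invent. Math. 169 (2007), 401--425.

\bibitem[Bg]{Bg} G. Bergman, \emph{The logarithmic limit-set of an algebraic variety}, Trans. Amer. Math. Soc. 157 (1971), 459--469.

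\bibitem[BH]{BH} R. Boutonnet, C. Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. IH\'ES 133 (2021), 1--46.

\bibitem[CK]{CK} D. Carter, G. Keller, \emph{Bounded elementary generation of $\SL_n(\mathcal O)$}, Amer. J. Math. 105 (1983), 673--687.

\bibitem[EKL]{EKL} M. Einsiedler, A. Katok, E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006), 513--560.

\bibitem[ELMV]{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel, A. Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. 58 (2012), 249--313.

\bibitem[F]{F} A. Fadeev, \emph{Classification of primitive ideals of $U(\mathfrak o(\infty))$ and $U(\mathfrak{sp}(\infty))$}, Ph.D. thesis, arXiv:2001.03858.

\bibitem[KKLM]{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss, G. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017), 253--277.

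\bibitem[Ma]{Ma} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Me]{Me} J. Mennicke, \emph{Finite factor groups of the unimodular group}, Ann. of Math. 81 (1965), 31--37.

\bibitem[Pa]{Pa} D. Passman, \emph{The algebraic structure of group rings}, Wiley, 1977.

\bibitem[PP1]{PP1} I. Penkov, A. Petukhov, \emph{On ideals in $\operatorname U(\mathfrak{sl}(\infty))$, $\operatorname U(\mathfrak o(\infty))$, $\operatorname U(\mathfrak{sp}(\infty))$}, arXiv:1511.01733.

\bibitem[PP2]{PP2} I. Penkov, A. Petukhov, \emph{Primitive ideals of $\operatorname U(\mathfrak{sl}(\infty))$}, arXiv:1608.08934.

\bibitem[Po]{Po} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. 118 (2003), 353--373.

\bibitem[St]{St} R. Steinberg, \emph{Some consequences of the elementary relations in $\SL_n$}, Contemp. Math. 45 (1985), 335--350.

\bibitem[W]{W} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

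\bibitem[Z]{Z} A. Zalesskii, \emph{Group rings of simple locally finite groups}, in: Finite and locally finite groups, Kluwer, 1995, 219--246.

\end{thebibliography}

\end{document}
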